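\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\bb}{\mathsf b}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The Optimal H\"older Exponent for the Porous Medium Equation]{A Monotonicity Formula and the Optimal H\"older Exponent for the Porous Medium Equation with $m$ Close to One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity of non-negative solutions of the porous medium equation in every dimension $d\ge2$ for $1<m\le1+\theta_0/d$, where $\theta_0$ is an absolute constant. The pressure is H\"older continuous with exactly the anomalous exponent $\alpha$ of the Aronson--Graveleau focusing solution, and its power $1/\alpha$ is Lipschitz in space. The proof rests on a monotonicity formula which is an equality on the focusing solution and also holds on Riemannian cones. On manifolds with conical singularities we obtain H\"older estimates, uniform up to vacuum, for all exponents below both $\alpha$ and the first indicial root of the tips.
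\end{abstract}
\maketitle

\section{Introduction}
Consider a non-negative solution of the porous medium equation (PME)
\begin{equation}\label{pme}
\partial_tu=\Delta(u^m),\qquad m>1,
\end{equation}
in dimension $d\ge2$. Its regularity is best expressed through the pressure $v=\frac m{m-1}u^{m-1}$. Where it is positive, $v$ satisfies
\begin{equation}\label{pressure}
\partial_tv=\delta v\Delta v+|\nabla v|^2,\qquad\delta=m-1 .
\end{equation}

In one dimension the pressure is Lipschitz \cite{Aro}. In higher dimensions it is H\"older continuous \cite{CF}, but in general not Lipschitz. Indeed, Aronson and Graveleau \cite{AG} showed that for exactly one exponent $\alpha=\alpha(m,d)\in(0,1)$ there is a radial self-similar solution which vanishes for $|x|\le|t|^{1/(2-\alpha)}$, $t<0$, is positive elsewhere, and has pressure $c|x|^\alpha$ when the hole closes at $t=0$. This exponent is determined by a nonlinear eigenvalue problem. It is a long-standing question whether radial focusing is the worst that can happen, i.e.\ whether $\alpha$ is the optimal H\"older exponent; see \cite[Chapter 19]{Va}, \cite{GS} and \cite{TU}.

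On a manifold with conical singularities there is a second obstruction to regularity. Roidos and Schrohe \cite{RS} showed that the behavior of strictly positive solutions near a tip is governed by the first nonzero eigenvalue of the cross-section. Their estimates depend on the lower bound of the solution, so that they give no modulus of continuity for the weak solutions which they construct from non-negative data.

We treat both problems for $m$ close to one. The main difficulty is that radial focusing is unstable: as $m$ decreases to one, non-radial self-similar solutions branch off again and again \cite{AA2}, and the intersection comparison of the radial theory \cite{AA1} does not apply to them. We use instead the functional
\begin{equation}\label{functional}
\int\Big(\frac v{|x|^\alpha}\Big)^{N}H\Big(\frac{(1-\eps)\,x\cdot\nabla v+\eps|x||\nabla v|}{v}\Big)\frac{dx}{|x|^d},\qquad N=\frac5{2\delta},
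\end{equation}
where $H$ is a convex function built from the focusing profile and $\eps>0$ is small. It is invariant under the scaling of the focusing solution and constant along that solution. Up to boundary terms, it is non-increasing along every solution with $\partial_tv\ge0$.

\begin{theorem}\label{T1}
There is an absolute constant $\theta_0>0$ with the following property. Let $d\ge2$, $1<m\le1+\theta_0/d$ and $\alpha=\alpha(m,d)$. Let $u$ be a weak solution of \eqref{pme} in $B_2\times(-2,0)\subset\R^d\times\R$ with $0\le v\le1$. Then:

{\rm(a)} In $B_1\times(-1,0)$ the function $v^{1/\alpha}$ is Lipschitz in $x$ and $v^{(2-\alpha)/\alpha}$ is Lipschitz in $t$, with constants depending only on $m$ and $d$. In particular,
\[
|v(x,t)-v(x',t')|\le C\big(|x-x'|^\alpha+|t-t'|^{\frac\alpha{2-\alpha}}\big).
\]

{\rm(b)} At the points of $B_1\times(-1,0)$ where $v>0$ we have, for all $i,j\ge0$,
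\[
|\partial_t^j\nabla^iv|\le C(m,d,i,j)\,v^{1-\frac{i+(2-\alpha)j}\alpha}.
\]

{\rm(c)} Neither H\"older exponent in {\rm(a)} can be increased. Moreover,
\[
\alpha=1-\tfrac14(d-1)\delta+O\big((d\delta)^{3/2}\big).
\]
\end{theorem}

For the second result we use the set-up of \cite{RS}. Let $\B$ be a compact connected $d$-dimensional manifold with boundary, whose metric in a collar $[0,1)\times\partial\B$ is $g=dr^2+r^2h(r)$, with $h(r)$ a family of metrics on $\partial\B$ that is smooth up to $r=0$. Each component of $\partial\B$ is one tip. Let $\lambda_1<0$ be the greatest nonzero eigenvalue of $\Delta_{h(0)}$, put
\begin{equation}\label{ebar}
\overline\eps=-\frac{d-2}2+\sqrt{\Big(\frac{d-2}2\Big)^2-\lambda_1},
\end{equation}
and choose $\Lambda\ge0$ with $\Ric_{h(0)}\ge-\Lambda$. We denote by $\mathcal E_0$ the smooth functions on $\B$ that are locally constant near $\partial\B$, and by $[\,\cdot\,]_\gamma$ the H\"older seminorm for the Riemannian distance.

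\begin{theorem}\label{T2}
Let $1<m\le1+\theta_0/(d+\Lambda)$ and $0<\gamma<\min\{\alpha(m,d),\overline\eps\}$. Then every solution of \eqref{pme} on $\B$ with strictly positive initial value in $\mathcal E_0$ and $v(0)\le1$ satisfies
\begin{equation}\label{conicest}
[v(t)]_\gamma\le Ct^{-\gamma/2},\qquad0<t\le1,
\end{equation}
where $C$ depends only on $\B$, $g$, $m$ and $\gamma$.
\end{theorem}

\begin{remark}
(a) The constant in \eqref{conicest} does not depend on a lower bound or on the smoothness of the data. Hence the estimate passes to pointwise limits. In particular it holds for the weak solutions with non-negative data constructed in \cite[Section 6]{RS}.

(b) Both numbers in Theorem \ref{T2} are exact exponents of solutions near a straight tip. The focusing solution solves \eqref{pme} on every cone. So does $u^m=1+r^{\overline\eps}\phi$ for small $r$, where $\phi$ is an eigenfunction for $\lambda_1$.

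(c) By scaling, Theorem \ref{T1}(a) gives a sharp Liouville theorem: a solution on $\R^d\times(-\infty,0)$ which is bounded on bounded sets and satisfies $v=o(|x|^\alpha+|t|^{\alpha/(2-\alpha)})$ at infinity is constant.

(d) We do not compute $\theta_0$, and we do not settle the question for all $m>1$. Nor do we claim the endpoint exponent in Theorem \ref{T2}.
\end{remark}

\subsubsection*{Outline of the paper} Section 2 contains notation and known estimates. In Section 3 we construct the focusing profile, with the uniform bounds we need, and the function $H$. The monotonicity formula is proved and localized in Section 4. We deduce Theorem \ref{T1} in Section 5. Section 6 provides two Liouville theorems on cones, from which Theorem \ref{T2} follows in Section 7.

\subsubsection*{Related work} B\'enilan bounded $\nabla u^m$ by Bernstein's method when $(m-1)^2(d-1)<1$; see \cite[Section 1]{GS} for this and later gradient bounds. Ara\'ujo \cite{Ara} obtained improved estimates at the free boundary for $m$ near one by comparison with the heat equation. The pressure is Lipschitz or smooth after a waiting time, or under flatness or monotonicity assumptions \cite{CVW,KKV,LWZ}. These results do not identify the optimal exponent, which enters \cite{AMU} as an unknown parameter. Finer asymptotics of positive solutions at a tip are given in \cite{RS2}. For radial functions, \eqref{functional} is a Lyapunov functional of the kind introduced by Zelenyak \cite{Ze} and Matano \cite{Ma} for equations in one space variable. The new point is that it has a monotone extension to functions without symmetry.

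\section{Preliminary Results}

\subsection{The PME in cylindrical variables}
Let $(Y,g_Y)$ be a closed connected manifold of dimension $d-1$. We write $C(Y)$ for the cone with metric $dr^2+r^2g_Y$ and tip $o$. Euclidean space, with an arbitrary origin, is $C(S^{d-1})$.

With $s=\log r$ we identify $C(Y)\setminus\{o\}$ with the cylinder $\R\times Y$, which carries the product metric and the parallel field $e=\partial_s$. Where $v>0$ put
\[
\ell=\log v,\qquad\varphi=v/r^2,\qquad\xi=\nabla\ell .
\]
Derivatives of $\ell$, and all derivatives and integrals in Section 4 other than $\nabla v$, refer to the product metric. Thus $|\xi|=r|\nabla v|/v$, and \eqref{pressure} becomes
\begin{equation}\label{cyl}
\partial_t\ell=\delta\varphi A,\qquad A=\Delta\ell+\bb(\xi),\qquad\bb(\xi)=\frac m\delta|\xi|^2+(d-2)\,\xi\cdot e .
\end{equation}

\subsection{Known estimates}
We use the following facts.
\begin{itemize}
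\item[(F1)] A bounded non-negative local weak solution in $\R^d$ is continuous \cite{DF}. On smaller cylinders it is a uniform limit of positive smooth solutions, obtained by lifting the Cauchy--Dirichlet data \cite{Va}. Where a solution lies between two positive constants, all its derivatives satisfy interior estimates \cite{LSU}.
\item[(F2)] (Local Aronson--B\'enilan estimate, \cite[Section 3]{LNVV}.) If $0<v\le1$ is a smooth solution on $B_R\times[0,T]$ in $\R^d$, then $\partial_tv\ge-C(m,d)(t^{-1}+R^{-2})v$ on $B_{R/2}\times(0,T]$.
\item[(F3)] (Kruzhkov's argument.) If $\partial_tf=\Delta F$ and both $f$ and $F$ are $\gamma$-H\"older in space, uniformly in time, then $f$ is locally $\gamma/2$-H\"older in time. Indeed, testing with a bump function of width $\rho$ gives $|f(x,t)-f(x,t')|\le C(\rho^\gamma+|t-t'|\rho^{\gamma-2})$.
\item[(F4)] (\cite[Theorems 1.1 and 4.2]{RS}.) For a strictly positive initial value in $\mathcal E_0$, the PME on $\B$ has a global solution. It is smooth in the interior for $t>0$, stays between the bounds of the data, and obeys the comparison principle. If $0<\gamma<\min\{\overline\eps,1\}$, it belongs to $C((0,T];\mathcal H_p^{s,\gamma+d/2}(\B)\oplus\mathcal E_0)$ for all $s$ and large $p$.
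\end{itemize}
In (F4), $\mathcal H^{s,\mu}_p$ is the Mellin--Sobolev space. By \cite[Lemma 2.5]{RS} we have $|\nabla u|\le Cr^{\gamma-1}$, so $[v(t)]_\gamma$ is locally bounded for $t>0$. Comparing $v$ with $\kappa v(\cdot,\kappa t)$, $\kappa>1$, as in \cite{BC}, we also see that $t\mapsto tv(x,t)$ is non-decreasing.

Finally we need a crude gradient bound of B\'enilan's type.

\begin{lemma}\label{bern}
Let $\delta(d+4)\le1$, and let $0<v\le1$ be a smooth solution on $\Omega\times[-1,0]$, where $\Omega$ is an open subset of a Riemannian manifold. If $\Omega'\Subset\Omega$, then $v|\nabla v|^2\le C$ on $\Omega'\times[-\frac12,0]$. The constant depends only on $d$, a lower Ricci bound and the $C^2$-norm of a cut-off function for $\Omega'$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $\mathcal P=\partial_t-\delta v\Delta-2\nabla v\cdot\nabla$. Then $\mathcal Pv=-|\nabla v|^2$ and, by Bochner's formula,
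\begin{align*}
\mathcal P|\nabla v|^2&=2\delta|\nabla v|^2\Delta v-2\delta v\big(|\nabla^2v|^2+\Ric(\nabla v,\nabla v)\big)\\
&\le\frac{\delta d}{2v}|\nabla v|^4+Cv|\nabla v|^2 .
\end{align*}
Hence $Q=v|\nabla v|^2$ satisfies $\mathcal PQ+2\delta\nabla v\cdot\nabla Q\le-Q^2/(2v^2)+CQ$. Let $\eta$ be a space-time cut-off. At a positive maximum of $\eta^2Q$ we find $\eta^2Q\le Cv^2(1+\eta|\nabla v|)\le C+C\eta\sqrt Q$.
\end{proof}

\section{The Focusing Solution}

In this section $\theta=d\delta$ is small, and $O(\cdot)$, $\lesssim$ and $\asymp$ involve absolute constants only. For $z>\alpha$ we write
\[
\zeta=z-\alpha,\qquad\lambda=z/\zeta>1,\qquad b(z)=\bb(ze).
\]
Along the focusing solution, $\partial_s^2\ell=-y(\partial_s\ell)$ for a function $y$ which we now construct.

\begin{lemma}\label{profile}
There are $\alpha\in(1-\theta,1)$ with $\alpha=1-\frac14(d-1)\delta+O(\theta^{3/2})$ and a solution $y$ of
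\begin{equation}\label{ode}
y'=b'-(b-y)\Big(\frac1\zeta+\frac{z-2}y\Big),\qquad z>\alpha,
\end{equation}
such that $y=\zeta(z+O(\theta))$.
\end{lemma}

\begin{proof}
The substitution $y=\zeta(z+\omega)$ turns \eqref{ode} into
\[
\delta\zeta^2\omega'=(z-2)(p\,\omega+f_1)+f_0,\qquad p=\frac{mz+\delta(d-2)}{z+\omega},
\]
where
\[
f_0=4m(1-\alpha)-\delta(d-2)\alpha-\delta(2-\alpha)^2,\qquad f_1=2m(1-\alpha)-\delta(d-\alpha).
\]
We have $f_0=-\delta(d-1)$ at $\alpha=1$, and $\partial_\alpha f_0=-4+O(\theta)$. So the values of $\alpha$ near $1$ with $|f_0|\le24\theta\sqrt\delta$ form a compact interval $I\subset(1-\theta,1)$. All of them have the stated expansion and satisfy $|f_1|\le4\theta$. For $|\omega|\le\frac1{10}$ we have $\frac12\le p\le2$ and $\partial_\omega(p\,\omega)\ge\frac12$.

Fix $\alpha\in I$. Start with $\omega=0$ at some point and solve towards $z=2$. As long as $|z-2|\ge\sqrt\delta$ we have $|f_1+f_0/(z-2)|\le28\theta$, so the strip $|\omega|\le60\theta$ is invariant. On the remaining interval $\frac12\le\zeta^2\le2$, and $|\omega|$ increases by at most $56\theta$. Letting the starting point tend to $\alpha$ or to $\infty$, we obtain solutions $\omega_-$ on $(\alpha,2]$ and $\omega_+$ on $[2,\infty)$ with $|\omega_\pm|\le120\theta$.

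These are the only solutions with $|\omega|\le\frac1{10}$. Indeed, $\int|z-2|\zeta^{-2}dz$ diverges at both ends, so a nonzero difference of two such solutions would be unbounded. By compactness, $\omega_\pm(2)$ therefore depend continuously on $\alpha$.

Consider the endpoint of $I$ where $f_0=24\theta\sqrt\delta$. There $-8\theta$ is a lower barrier for $\omega_-$. On $[2-\sqrt\delta,2]$ we have $\omega_-'\ge10\theta/\sqrt\delta$ wherever $\omega_-\le0$. Hence $\omega_-(2)>0$, and in the same way $\omega_+(2)<0$. At the other endpoint both signs are reversed. So $\omega_-(2)=\omega_+(2)$ for some $\alpha\in I$.
\end{proof}

Put $\Psi=(b-y)/\zeta$. Then
\begin{equation}\label{Psi}
\Psi'=\frac{z-2}y\,\Psi,\qquad\delta\Psi=z\lambda(1+O(\theta)),\qquad\frac{z-2}z=\frac{2-\lambda}\lambda+O(\theta).
\end{equation}

\begin{lemma}\label{focus}
On every cone $C(Y)$ there is a radial self-similar weak solution for $t<0$ which vanishes exactly for $r\le|t|^{1/(2-\alpha)}$ and has $v(\cdot,0)=cr^\alpha$ with $c>0$.
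\end{lemma}

\begin{proof}
Since $y\asymp z\zeta$, the equation $dz/d\varsigma=-y(z)$ has a solution on $(0,\infty)$ which tends to $\infty$ as $\varsigma\to0$ and to $\alpha$, exponentially fast, as $\varsigma\to\infty$. Put $\varsigma=s-(2-\alpha)^{-1}\log|t|$ and
\[
v=\frac{r^2}{(2-\alpha)\,\delta\,|t|\,\Psi(z(\varsigma))}\quad\text{for }\varsigma>0,\qquad v=0\quad\text{otherwise}.
\]
By \eqref{Psi}, $\partial_s\ell=z$ and $\partial_t\ell=\zeta/((2-\alpha)|t|)=\delta\varphi(b-y)$. This is \eqref{cyl}. As $\varsigma\to0$, $v$ tends to zero and $\partial_rv=zv/r$ stays bounded, so we have a weak solution. Finally, $\log(v/r^\alpha)$ is a function of $\varsigma$ whose derivative $\zeta$ is integrable at $\infty$.
\end{proof}

Thus $\alpha$ is the Aronson--Graveleau exponent. The uniqueness result of \cite{AG} is needed only for this identification.

Next, with $N=5/(2\delta)$, define $K$ and $H$ on $(\alpha,\infty)$ by
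\[
\frac{K'}K=\frac{\zeta\,(Ny-(z-2)\Psi)}{y^2},\quad K(2)=1,\qquad H(z)=\zeta\int_\alpha^z\frac{K(z')}{(z'-\alpha)^2}\,dz',
\]
and let $H=0$ for $z\le\alpha$. Then $\zeta H'-H=K$ and $\zeta H''=K'$. We write
\[
h_1=H'/H,\qquad h_2=H''/H,\qquad E_0=N\zeta+z-2,\qquad\Gamma=(\lambda-1)^2+\tfrac32\asymp\lambda^2 .
\]

\begin{lemma}\label{Hlemma}
{\rm(a)} $\delta zh_1=\Gamma(1+O(\theta))$ and $h_2=h_1^2(1+O(\theta))$.

{\rm(b)} Let $k=8/(5\delta)$. For every $j\geq0$ we have $\lambda^jH\le C(m,d,j)z^{k-1}$.

{\rm(c)} With $S=H'y+H\Psi$ and $B=NH+(z-2)H'$,
\[
E_0S-Bb=H''y^2,\qquad S'-B-H'(b'-E_0)=2H''y .
\]
\end{lemma}

\begin{proof}
Let $h_0=\Gamma/(\delta z)$. By \eqref{Psi}, $\delta zK'/K=\frac52-\lambda(2-\lambda)+O(\theta\lambda^2)$, that is, $K'/K=h_0(1+O(\theta))$. In particular $K$ vanishes to infinite order at $\alpha$. Both $1/\zeta$ and $h_0'/h_0$ are $O(\lambda/z)=O(\delta h_0)$. Hence
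\[
\Big(\frac K{\zeta^2h_0}\Big)'=\frac K{\zeta^2}(1+O(\theta)),
\]
and integration gives $K/(\zeta H)=h_0(1+O(\theta))$. Since $h_1=K/(\zeta H)+1/\zeta$ and $h_2=K'/(\zeta H)$, (a) follows. So does (b), because $\Gamma\to\frac32$ as $z\to\infty$.

For (c) insert $b=y+\zeta\Psi$. The left hand sides become $K(Ny-(z-2)\Psi)$ and $H''y+K(N-\Psi')$. Now use \eqref{Psi} and the definition of $K$.
\end{proof}

\section{The Monotonicity Formula}

Let $\Ric_Y\ge-\Lambda$ with $\Lambda\ge0$, and from now on let $\theta=\delta(d+\Lambda)$. Fix $\eps\in(0,\frac12]$. For a solution $v$ on part of $C(Y)$ define
\[
z=(1-\eps)\,\xi\cdot e+\eps|\xi|,\qquad Z=(v/r^\alpha)^N,\qquad G=ZH(z)
\]
where $v>0$, and $G=0$ elsewhere. Note that $\xi\cdot e\le z\le|\xi|$. All functions of Section 3 are evaluated at this $z$. In $\R^d$, the integral of $G$ over the cylinder is \eqref{functional}.

\subsection{The pointwise inequality}

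\begin{theorem}[Monotonicity formula]\label{mono}
There are absolute constants $\eps,\theta_0,C>0$ such that the following holds for $\theta\le\theta_0$. If $v$ is a positive smooth solution, then on $\{z>\alpha\}$ there are vector fields $W,V$ and a function $\cD$ with
\begin{equation}\label{identity}
\partial_tG=\delta\Div\big(\varphi G\,(h_1W+V)\big)-\delta\varphi G\,\cD,\qquad|V|\le C\lambda|\xi|/\delta,
\end{equation}
and, for all $\kappa\in[0,1]$,
\begin{equation}\label{key}
\cD+\kappa V\cdot e\ge\frac{h_2}2|W|^2+\frac{\kappa|\xi|}{8\delta}-\frac{C\lambda^2}\delta\max\{-A,0\}.
\end{equation}
The function $G$ and the field $\varphi G(h_1W+V)$, extended by zero, are $C^1$.
\end{theorem}

In particular $\cD\ge0$ wherever $\partial_tv\ge0$. The proof also shows that $\cD=0$ on the focusing solution.

\begin{proof}
We use a further constant $J\ge2$. Implied constants are absolute and independent of $\eps$ and $J$. We shall choose first $\eps$ small, then $J$ large and finally $\theta_0$ small.

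\underline{Step 1. The identity.} Put $n=\xi/|\xi|$ and $\beta=1-n\cdot e$. Let $\Pi$ be the orthogonal projection onto $n^\perp$, and let
\begin{gather*}
a=(1-\eps)e+\eps n,\qquad X=\nabla^2\ell,\qquad w=\nabla z=Xa,\\
E=\nabla\log(\varphi Z)=(N+1)\xi-(N\alpha+2)e .
\end{gather*}
Then $z=a\cdot\xi=|\xi|(1-(1-\eps)\beta)$ and $a\cdot e=1-\eps\beta$. Since $\partial_t\xi=\delta\varphi(\nabla A+A(\xi-2e))$,
\[
\partial_tG=\delta\varphi G\big[\big(N+h_1(z-2+2\eps\beta)\big)A+h_1\,a\cdot\nabla A\big].
\]
By Bochner's formula,
\[
a\cdot\nabla A=\Div w-\Ric(a,\xi)-\frac\eps{|\xi|}|X\Pi|^2+w\cdot D\bb ,
\]
where $D\bb=(2m/\delta)\xi+(d-2)e$ and $|X\Pi|$ is the Hilbert--Schmidt norm. Define
\begin{gather*}
\tau=h_1(z-2)-\frac{2m}\delta-1,\qquad\tilde\tau=\tau+2\eps\beta h_1,\qquad\mu=h_1y+\Psi-b'-E_0,\\
U=\tau(\xi-ze)+\mu e,\qquad U_z=\tau'(\xi-ze)+(\mu'-\tau)e,\\
\varrho=\min\{J\beta\lambda^2,1\},\qquad\chi=\chi(z,\beta)=(1-\varrho)^2,\qquad F=h_1w+D\bb+E+\chi U .
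\end{gather*}
We have $\Div(\varphi GF)=\varphi G((E+h_1w)\cdot F+\Div F)$ and $\Div U=\tau\tr X+w\cdot U_z$. Hence $\partial_tG=\delta\Div(\varphi GF)-\delta\varphi G\cD$ with
\begin{equation}\label{D}
\begin{split}
\cD={}&h_2|w|^2+\frac{\eps h_1}{|\xi|}|X\Pi|^2+h_1\Ric(a,\xi)+(\chi\tau-\tilde\tau)\tr X+\chi_\beta\,U\cdot\nabla\beta\\
&+w\cdot\big(2h_1E+\chi h_1U+\chi U_z+\chi_zU\big)+|E|^2+\chi E\cdot U+\cR,
\end{split}
\end{equation}
where
\[
\cR=E\cdot D\bb-\big(N+h_1(z-2+2\eps\beta)\big)\bb .
\]
Below we choose a vector $w_0=w_0(\xi)$ and set $W=w-w_0$, $V=F-h_1W$. As $z\to\alpha$, the coefficients of $F$ and their derivatives grow at most like powers of $\lambda$. So the $C^1$ statement follows from Lemma \ref{Hlemma}(b).

Since $a=(z/|\xi|)n+(1-\eps)\Pi e$, we have
\begin{equation}\label{trace}
\tr X=\frac{w\cdot\xi}z+T_X,\qquad T_X=\tr(\Pi X\Pi)-(1-\eps)\frac{|\xi|}zX(n,\Pi e),
\end{equation}
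so that $|T_X|\lesssim\sqrt d\,|\xi||X\Pi|/z$. Moreover,
\begin{equation}\label{geom}
\nabla\beta=-\frac{X\Pi e}{|\xi|},\qquad|\Pi e|^2\le2\beta,\qquad\Ric(a,\xi)\ge-\eps\Lambda|\xi|\min\{1,2\beta\}.
\end{equation}

\underline{Step 2. The radial case and the size of the coefficients.} A subscript $0$ on $\cR$ denotes its value at $\beta=0$ for the same $z$. At $\beta=0$ we have $\xi=ze$, $\chi=1$, $E=E_0e$ and $U=\mu e$. Since $S=H(b'+E_0+\mu)$, Lemma \ref{Hlemma}(c) says that
\begin{equation}\label{radial}
h_1(2E_0+\mu)+\mu'-\tau=2h_2y,\qquad E_0^2+E_0\mu+\cR_0=h_2y^2 .
\end{equation}
Thus $\cD=h_2|w+ye|^2+\eps h_1|X\Pi|^2/|\xi|$ when $\beta=0$.

Let
\[
P=\tfrac52-\Gamma\,\frac{2-\lambda}\lambda=(\lambda-2)^2+5\Big(1-\frac1\lambda\Big).
\]
This function increases on $[1,\infty)$, with $P(1)=1$, $P(3)=\frac{13}3$ and $P\asymp\lambda^2$. By Section 3, the quantities $h_1y$, $\Psi$, $b'$ and $E_0$, multiplied by $\delta/z$, equal $\Gamma/\lambda$, $\lambda$, $2$ and $5/(2\lambda)$ up to $O(\theta\lambda)$. Together with \eqref{radial} and $h_1'=h_2-h_1^2=O(\theta h_1^2)$ this gives
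\begin{equation}\label{sizes}
\begin{aligned}
\delta\tau&=\tfrac12-P+O(\theta\lambda^2),&\hat\mu:=\frac{\delta\mu}z&=2(\lambda-2)+O(\theta\lambda),\\
\frac{\delta\tau'}{h_1}&=O(\theta\lambda^2),&\frac{\delta(\mu'-\tau)}{h_1z}&=O(\theta\lambda).
\end{aligned}
\end{equation}

\underline{Step 3. The case $|\xi|\le4z$.} Put $q=\xi/z-e$ and $\sigma=|\xi|^2/z^2-1$. Then
\begin{equation}\label{q}
\sigma\asymp\beta\lesssim\varrho,\qquad q\cdot e=-\eps\beta|\xi|/z,\qquad|q|^2=\sigma-2q\cdot e .
\end{equation}
Write $\hat E=\delta E/z$, $\hat U=\delta U/z=\hat\mu e+\delta\tau q$ and $\hat\cR=\delta^2\cR/z^2$. Where $\chi\ne0$ we have $\varrho=J\beta\lambda^2$, and hence $|\hat U|\lesssim\lambda$. Also $\chi\tau-\tilde\tau=O(\varrho\lambda^2/\delta)$.

Insert \eqref{trace} into \eqref{D}. By \eqref{geom},
\[
|(\chi\tau-\tilde\tau)T_X|+|\chi_\beta U\cdot\nabla\beta|\lesssim\sqrt{Jd\varrho}\;\frac{\lambda^2}\delta\,|X\Pi|,\qquad\text{while}\qquad\frac{\eps h_1}{|\xi|}\asymp\frac{\eps\lambda^2}{\delta z^2}.
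\]
So the sum of these two terms, the term with $|X\Pi|^2$ and the Ricci term is at least $-CJ\eps^{-1}\theta\lambda^2\varrho\,z^2/\delta^2$.

The terms linear in $w$ add up to $(h_1z/\delta)\,w\cdot(2\hat E+\chi\hat U+\mathbf r)$, where
\[
\mathbf r=\chi\frac{\delta\tau'}{h_1}\,q+\chi\frac{\delta(\mu'-\tau)}{h_1z}\,e+\frac{\chi_z}{h_1}\,\hat U+\frac{\delta(\chi\tau-\tilde\tau)}{h_1z}\,\frac\xi z .
\]
Since $\chi_z=O(\varrho\lambda/z)$, the last two summands are $O(\delta\varrho)$. We complete the square with
\[
w_0=-\frac{h_1z}{2\delta h_2}\,(2\hat E+\chi\hat U+\mathbf r)
\]
and obtain
\begin{equation}\label{square}
\frac{\delta^2}{z^2}\big(\cD-h_2|W|^2\big)\ge\hat\cR-\frac{\chi^2}4|\hat U|^2-\mathcal S-CJ\eps^{-1}\theta\lambda^2\varrho,
\end{equation}
where
\[
4\mathcal S=\frac{h_1^2}{h_2}\,|2\hat E+\chi\hat U+\mathbf r|^2-|2\hat E+\chi\hat U|^2 .
\]
By \eqref{radial}, the right hand side of \eqref{square} vanishes exactly at $\beta=0$, and $w_0=-ye$ there. It therefore suffices to estimate how each term changes with $\beta$ at fixed $z$.

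Say that a vector $\mathbf v(\xi)$ has \emph{size} $\mathsf s$ if its value at $\beta=0$ is $v_0(z)e$ and
\[
|v_0|\lesssim\mathsf s\lambda,\qquad|\mathbf v-v_0e|\lesssim\mathsf s\lambda\sqrt\varrho,\qquad|\mathbf v\cdot e-v_0|\lesssim\mathsf s\lambda\varrho .
\]
The scalar product of vectors of sizes $\mathsf s$ and $\mathsf s'$ differs from its value at $\beta=0$ by $O(\mathsf s\mathsf s'\lambda^2\varrho)$. By \eqref{q}, the vectors $q$, $\chi\lambda^2q$ and $\chi\lambda e$ have size $1$. By \eqref{sizes}, $\hat E$ and $\chi\hat U$ then have size $1$, and $\mathbf r$ has size $\theta$. As $h_1^2/h_2=1+O(\theta)$ depends only on $z$, the term $\mathcal S$ changes by $O(\theta\lambda^2\varrho)$.

Next,
\begin{align*}
\hat\cR={}&\hat E\cdot\Big(2m\frac\xi z+\frac{\delta(d-2)}ze\Big)\\
&-\Big(\frac52+\delta h_1(z-2+2\eps\beta)\Big)\Big(m(1+\sigma)+\frac{\delta(d-2)}z(1+q\cdot e)\Big).
\end{align*}
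With \eqref{sizes} and \eqref{q} we find
\begin{align*}
\hat\cR-\hat\cR_0&=\sigma P+O\big((\eps+\theta)\lambda^2\sigma\big),\\
|\hat U|^2-\hat\mu^2&=\sigma(P-\tfrac12)^2+O\big((\eps+\theta)\lambda^4\sigma\big).
\end{align*}
Consequently the right hand side of \eqref{square} is at least $\mathcal M-CJ\eps^{-1}\theta\lambda^2\varrho$, where
\[
\mathcal M=\sigma\Big[P-\frac{\chi^2}4\Big(P-\frac12\Big)^2-C(\eps+\theta)(\lambda^2+\chi^2\lambda^4)\Big]+\frac{1-\chi^2}4\,\hat\mu^2 .
\]

If $\lambda\le3$, then $1\le P\le\frac{13}3$ and so $P-\frac14(P-\frac12)^2\ge\frac12$. For small $\eps$ and $\theta$ this gives $\mathcal M\ge\sigma/4\gtrsim\lambda^2\varrho/J$.

If $\lambda\ge3$, then $\hat\mu^2/4\ge\lambda^2/10$. Moreover $1-\chi^2\ge\varrho$ and $\chi^2\lambda^4\sigma\lesssim\lambda^2\varrho/J$. For small $\eps$ and $\theta$ we have $P\ge C(\eps+\theta)\lambda^2$, and therefore $\mathcal M\ge(\frac1{10}-C/J)\lambda^2\varrho$.

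We now fix $\eps$ and $J$ accordingly. For small $\theta_0$ and an absolute $c>0$ we get
\[
\cD\ge h_2|W|^2+c\,z^2\lambda^2\varrho/\delta^2 .
\]
Finally, $V=h_1w_0+D\bb+E+\chi U$. So $\delta V/z$ has size $1$, and its value at $\beta=0$ is $(\delta\Psi/z)e$. Hence $|V|\lesssim z\lambda/\delta$ and $V\cdot e\ge(\frac12-C\varrho)z\lambda/\delta$. Since $z\ge|\xi|/4$ and $\delta$ is small, \eqref{key} follows.

\underline{Step 4. The case $|\xi|>4z$.} Here $\beta>\frac34$, so $\chi$ vanishes identically. Let $w_0=-h_1E/h_2$. Then $|w_0|\lesssim z|\xi|$ and $|V|\lesssim|\xi|/\delta$. Inserting $\tr X=A-\bb$ into \eqref{D} gives
\[
\cD=h_2|W|^2+\frac{\eps h_1}{|\xi|}|X\Pi|^2+h_1\Ric(a,\xi)-\tilde\tau A+\cR_1,
\]
where
\begin{align*}
\cR_1&=\Big(1-\frac{h_1^2}{h_2}\Big)|E|^2+E\cdot D\bb-\Big(N+\frac{2m}\delta+1\Big)\bb\\
&=\frac1{\delta^2}\Big(\frac{|\xi|^2}2-5\,\xi\cdot e+O(\theta|\xi|^2)\Big).
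\end{align*}
As $\xi\cdot e\le z\le|\xi|^2/(16\alpha)$, we have $\cR_1\ge|\xi|^2/(8\delta^2)$. By \eqref{sizes}, $-\tilde\tau\asymp\lambda^2/\delta$, provided $\eps$ was chosen small enough.

It remains to absorb the Ricci term, which is at least $-\eps\Lambda h_1|\xi|$. Note that $\bb\asymp|\xi|^2/\delta$. If $A\ge\bb/2$, the term $-\tilde\tau A\gtrsim\lambda^2|\xi|^2/\delta^2$ absorbs it. If $A<\bb/2$, then $|\tr X|\ge\bb/2$, and \eqref{trace} gives $|W|+\sqrt d\,|X\Pi|\gtrsim z|\xi|/\delta$. Since $h_2\ge h_1/|\xi|$, it follows that
\[
\frac{h_2}2|W|^2+\frac{\eps h_1}{|\xi|}|X\Pi|^2\gtrsim\frac{\eps h_1|\xi|}{d\delta^2},
\]
which absorbs it because $\Lambda d\delta^2\le\theta^2$. In both cases
\[
\cD\ge\frac{h_2}2|W|^2+\frac{|\xi|^2}{8\delta^2}-\frac{C\lambda^2}\delta\max\{-A,0\},
\]
and \eqref{key} follows.
\end{proof}

\subsection{A local bound for the functional}
From now on $\theta\le\theta_0$, and constants may depend on $m$ and $Y$. We may assume $\delta\le\frac1{40}$, so that the exponent $k$ of Lemma \ref{Hlemma} satisfies
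\begin{equation}\label{Nk}
N-\tfrac32(k+2)\ge1 .
\end{equation}

\begin{proposition}\label{local}
Let $0\le v\le1$ be continuous on $\{0<r\le1\}\times[-1,0]$ and a smooth solution where it is positive. Assume:
\begin{itemize}
\item[(i)] $\partial_tv\ge-Lv$ and $r^2v|\nabla v|^2\le L$ on $\{v>0\}$;
\item[(ii)] $\varphi Z|\xi|^k\to0$ as $r\to0$, uniformly on $\{v>0,\ z>\alpha\}$.
\end{itemize}
Then $\int_{\{r\le1/2\}}G(\cdot,0)\le C(m,Y,L)$.
\end{proposition}

\begin{proof}
Let $\eta=\eta_1(s)\eta_2(s)\eta_3(\ell)$ be a product of monotone cut-off functions with bounded derivatives. Here $\eta_1$ falls from $1$ to $0$ on $\frac12\le r\le\frac34$, $\eta_2$ rises from $0$ to $1$ on $[s_0,s_0+1]$, and $\eta_3$ rises from $0$ to $1$ on $[\ell_0,\ell_0+1]$.

We test \eqref{identity} with $\psi=(1+r)(1+t)^{N+1}\eta^2$. With $\kappa=r/(1+r)$ we have $|\nabla\psi-\kappa\psi e|\le4|\nabla\eta|$ and
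\[
h_1|\nabla\psi||W|\le\tfrac12h_2\psi|W|^2+2\kappa^2\psi+16|\nabla\eta|^2 .
\]
Furthermore $\delta\varphi A\ge-L$ by (i). So \eqref{key} and Lemma \ref{Hlemma}(b) give
\begin{align*}
\frac d{dt}\int\psi G\le{}&\int\psi G\Big(\frac{C\lambda^2}{1+t}-\frac{r\varphi|\xi|}{32}\Big)\\
&+C\int\varphi Z|\xi|^k\big(|\nabla\eta|+|\nabla\eta|^2\big)+2\int G\,(\partial_t\eta^2)_+ ,
\end{align*}
where all integrals extend over $\{v>0,\ z>\alpha\}$.

The first integrand is positive only where $r\varphi\le C\lambda^2/((1+t)|\xi|)$. Since $Z=(r\varphi)^Nr^{(1-\alpha)N}$, it is at most
\[
Cr^{(1-\alpha)N}\lambda^{2N+2}H|\xi|^{-N}\le Cr^{(1-\alpha)N}.
\]
This is integrable over $s<0$, because $\alpha<1$.

By (i), $|\xi|^2\le Lv^{-3}$. Hence \eqref{Nk} yields $G+\varphi Z|\xi|^{k+2}\le Cv$ on each set where $r$ is bounded from below. In particular the contribution of $\nabla\eta_1$ is bounded. Moreover, $|\nabla\eta_3|\le C|\xi|$, and $\int(\partial_t\eta_3^2)_+\,dt\le1+CL$ at each point since $\partial_t\ell\ge-L$. So the contributions of the derivatives of $\eta_3$ vanish as $\ell_0\to-\infty$. After that we let $s_0\to-\infty$, and the contribution of $\nabla\eta_2$ vanishes by (ii). As $\psi=0$ at $t=-1$, integration in time completes the proof.
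\end{proof}

\section{Proof of Theorem \ref{T1}}

Part (c) follows from Lemmas \ref{profile} and \ref{focus}. For (a) and (b) we may assume by (F1) that $v$ is positive and smooth up to $t=0$. Put $f=v^{1/\alpha}$.

\subsubsection*{Estimates at unit scale} We first note the following.
\begin{itemize}
\item[$(*)$] If a solution on $B_1\times[-1,0]$ has $f(0,0)=1$ and $|\nabla f|\le2$, then on a cylinder $B_c\times[-c,0]$ of fixed size $v$ is bounded from below and each of its derivatives is bounded.
\end{itemize}
Indeed, as long as $f(0,\cdot)\le2$ on $[t,0]$, both $u$ and $u^m$ are uniformly Lipschitz in $x$ there. By (F3) and continuity, $\frac12\le f\le\frac32$ on a cylinder of fixed size, and (F1) applies.

\subsubsection*{The gradient bound} Let $|x_0|\le\frac74$ and $-\frac32\le t_1\le0$. Rescale $B_{1/8}(x_0)\times[t_1-\frac1{64},t_1]$ to unit size. Condition (i) of Proposition \ref{local} holds by (F2) and Lemma \ref{bern}. Condition (ii) holds because $\xi\to0$ at $x_0$, so that $\{z>\alpha\}$ stays away from $x_0$. Writing $G_{x_0}$ for the integrand centered at $x_0$, we obtain
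\begin{equation}\label{allcenters}
\int_{B_{1/16}(x_0)}G_{x_0}(x,t_1)\,\frac{dx}{|x-x_0|^d}\le C(m,d).
\end{equation}

Let $D=\min\{\frac32-|x|,(t+\frac32)^{1/2}\}$, and let $(x_1,t_1)$ maximize $D|\nabla f|$ over $\overline B_{3/2}\times[-\frac32,0]$. Put $Q=|\nabla f(x_1,t_1)|$. It suffices to bound $Q$ under the assumption $D(x_1,t_1)Q\ge100$. Let $v_1=v(x_1,t_1)$ and $\rho=f(x_1,t_1)/Q$. Then $\rho\le1/Q$ and $\rho^2/v_1\le1/Q^2$. By maximality, the solution
\begin{equation}\label{rescale}
v_1^{-1}\,v(x_1+\rho x,\;t_1+\rho^2t/v_1)
\end{equation}
satisfies the assumptions of $(*)$.

Choose the center $x_0=x_1-2\rho\nabla f(x_1,t_1)/Q$. At $(x_1,t_1)$ we then have $\xi=2\alpha e$, so that $z=2\alpha$, and $Z=(Q/2)^{\alpha N}$. By $(*)$, at time $t_1$ we have $z\ge\frac32\alpha$ and $Z\ge cQ^{\alpha N}$ on a ball $B_{c\rho}(x_1)\subset B_{1/16}(x_0)$. Now \eqref{allcenters} gives $Q^{\alpha N}\le C$. Hence $|\nabla f|\le C$ on $B_{5/4}\times[-\frac54,0]$.

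\subsubsection*{Higher derivatives and regularity in time} Given $(x_1,t_1)\in B_1\times(-1,0)$, apply $(*)$ to \eqref{rescale} with $\rho=cv_1^{1/\alpha}$ and $c$ small. This gives (b). For $i=0$ and $j=1$, (b) says that $\partial_tv^{(2-\alpha)/\alpha}$ is bounded, which completes the proof of (a). \hfill$\square$

\section{Liouville Theorems on Cones}

We start with the linear equation. Let $\overline\eps(Y)$ be the number \eqref{ebar} for $Y$; note that $\overline\eps(S^{d-1})=1$. The mean over $Y$ of a function on $C(Y)$ will be regarded as a radial function on $\R^d$. If $\partial_tf=\Delta F$ away from $o$, with $f$ and $F$ continuous up to $o$, then the means satisfy the same equation on all of $\R^d$. This is because, for $d\ge2$, the origin can be cut off by functions whose Laplacians tend to zero in $L^1$.

\begin{lemma}\label{linear}
Let $f$ be continuous on $C(Y)\times(-\infty,0]$ and solve the heat equation away from $o$. If $\sup_t[f(t)]_\gamma<\infty$ for some $0<\gamma<\min\{1,\overline\eps(Y)\}$, then $f$ is constant.
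\end{lemma}

\begin{proof}
Let $f_*(r,t)$ be the coefficient of $f$ along a non-constant eigenfunction of $\Delta_Y$, with eigenvalue $-\nu(\nu+d-2)$, $\nu\ge\overline\eps(Y)$. Then $|f_*|\le Cr^\gamma$, and $r^{-\nu}f_*$ solves the radial heat equation in dimension $d+2\nu$. For $c=2(d-2+\nu+\gamma)$, the function $(r^2+c(t+T))^{(\gamma-\nu)/2}$ is a supersolution of that equation. The maximum principle for $f_*$ gives
\[
|f_*|\le Cr^\nu\big(r^2+c(t+T)\big)^{(\gamma-\nu)/2}+\kappa r^\nu
\]
for $t>-T$ and every $\kappa>0$. Letting $T\to\infty$ and $\kappa\to0$ we get $f_*=0$.

So $f$ is radial and defines a caloric function on $\R^d$. Its spatial differences are bounded ancient caloric functions, hence constant. Thus $f$ is affine in $x$, and it is constant since $\gamma<1$.
\end{proof}

In the nonlinear statement the spectrum of $Y$ plays no role. Put $M(R,t)=\max_{r\le R}v(\cdot,t)$.

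\begin{proposition}\label{nonlinear}
Let $\delta(d+\Lambda)\le\theta_0$. Let $u\ge0$ be continuous on $C(Y)\times(-\infty,0]$ and non-decreasing in $t$. Assume that, away from $o$, it solves \eqref{pme} in the sense of distributions and is smooth where positive, with
\begin{equation}\label{gradhyp}
r^2v|\nabla v|^2\le CM(2r,t)^3 .
\end{equation}
If $v\le C_0(1+r)^\gamma$ for some $0<\gamma<\alpha$, then $v$ is constant.
\end{proposition}

\begin{proof}
Let $\bar u$ and $\Phi$ be the means of $u$ and $u^m$, so that $\partial_t\bar u=\Delta\Phi$ on $\R^d$. Since $\partial_tu\ge0$, the function $\Phi$ is non-decreasing in $r$, and $u^m$ is subharmonic away from $o$. The local mean value inequality gives
\begin{equation}\label{mvi}
\max_{r\le R_1}u^m(\cdot,t)\le C\Big(\frac{R_2}{R_2-R_1}\Big)^d\,\Phi(R_2,t),\qquad R_1<R_2 .
\end{equation}

\underline{Step 1.} We prove the Aronson--Caffarelli inequality \cite{AC} in this setting:
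\begin{equation}\label{AC}
M(R,t-T)\le C\big(v(o,t)+R^2/T\big).
\end{equation}
For $t_1<t_2$ we have $\Delta\int_{t_1}^{t_2}\Phi\,dt\le\bar u(\cdot,t_2)$, and therefore
\[
\Phi(R_2,t_1)\le u^m(o,t_2)+\frac{R_2^2}{t_2-t_1}\max_{r\le R_2}u(\cdot,t_2).
\]
For $0\le\sigma\le1$ let $\mathsf m(\sigma)$ be the maximum of $u$ over $r\le(1+\sigma)R$ at time $t-(1-\sigma)T$. By \eqref{mvi} and Young's inequality there is a $p>0$ such that, for $\sigma<\sigma'$,
\[
\mathsf m(\sigma)^m\le\tfrac12\mathsf m(\sigma')^m+C(\sigma'-\sigma)^{-p}\big(u^m(o,t)+(R^2/T)^{m/\delta}\big).
\]
The usual iteration removes the first term on the right and gives \eqref{AC}.

\underline{Step 2.} If $v(o,t_1)=0$ for some $t_1$, let $I=(-\infty,t_1)$. Otherwise let $I=(-\infty,0]$. We claim that $z\le\alpha$ on $\{v>0\}$ for $t\in I$.

Condition (ii) of Proposition \ref{local} holds on compact subintervals of $I$. In the first case, $M(2r,t)\le Cr^2$ by \eqref{AC}, so \eqref{gradhyp} and \eqref{Nk} give $\varphi Z|\xi|^k\le Cr^{(2-\alpha)N}$. In the second case, $v$ is positive and uniformly continuous near $o$. Interior estimates on cylinders of size comparable to $r$ then give $\xi\to0$ as $r\to0$.

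For $t_2\in I$, $R\ge1$ and $M_R=C_0(1+R)^\gamma$, apply Proposition \ref{local} to $M_R^{-1}v(Rx,t_2+R^2t/M_R)$. The constant $L$ is independent of $R$, and we find
\[
\int_{\{r\le R/2\}}G(\cdot,t_2)\le C(M_R/R^\alpha)^N\to0\qquad\text{as }R\to\infty .
\]
So $G=0$, which is the claim.

\underline{Step 3.} For $t\in I$ we now have $\partial_s\ell\le\alpha$, and hence
\begin{equation}\label{doubling}
M(R,t)\ge(R/R')^\alpha M(R',t),\qquad R\le R'.
\end{equation}
Suppose that $M=M(4\rho,t)>0$. By \eqref{mvi} and \eqref{doubling}, the mean of $u(\cdot,t)$ over $r\le3\rho$ is at least $cM^{1/\delta}$. Testing the equation with a radial cut-off supported in $r\le4\rho$, we obtain
\begin{equation}\label{back}
M(4\rho,t-T)\ge cM\qquad\text{for }T=c\rho^2/M .
\end{equation}
With \eqref{AC} and \eqref{doubling} it follows that, for $0<\kappa<1$,
\[
c\kappa^\alpha M\le M(\kappa\rho,t-T)\le Cv(o,t)+C\kappa^2M .
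\]
Taking $\kappa$ small and then $\rho\to\infty$ gives $\sup v(\cdot,t)\le Cv(o,t)$ for $t\in I$.

In the first case of Step 2, $v$ therefore vanishes for $t\le t_1$. By the growth assumption and Gronwall's inequality for $\int\bar u\,(1+|x|^2)^{-p}dx$ with $p$ large, $v$ vanishes identically.

\underline{Step 4.} In the second case $v$ is bounded. By \eqref{back} with $t=0$ and $\rho\to\infty$, and by Step 3, $v(o,t)\ge c>0$ for all $t$. As $\Phi$ is non-decreasing in $r$, each cross-section contains a point where $v\ge c$. Along a curve in the cylinder with velocity $-(1-\eps)e+\eps n'$, where $n'\perp e$ and $|n'|\le1$, the derivative of $\ell$ is at least $-z\ge-\alpha$. In time $\operatorname{diam}(Y)/\eps$ such curves reach a whole cross-section. So $v$ is bounded from below by a positive constant.

Since $u$ is monotone in $t$, it follows that $c_1\Delta\Phi\le\partial_t\Phi\le c_2\Delta\Phi$ on $\R^d$, with $c_1,c_2>0$. Let $\Phi_0=\Phi-\inf\Phi$, and suppose that $\Phi_0(x_0,0)>0$ for some $x_0$. Then for all $T>0$,
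\[
\Phi_0(x_0,0)\le\big(e^{c_2T\Delta}\Phi_0(\cdot,-T)\big)(x_0).
\]
As $\Phi_0$ is bounded, its mean over $|x|\le C\sqrt T$ at time $-T$ is at least $c>0$ for large $T$. From $\Phi_0(\cdot,t)\ge e^{c_1(T+t)\Delta}\Phi_0(\cdot,-T)$ and $T\to\infty$ we get $\inf\Phi_0>0$, which is absurd.

Hence $\Phi$ is constant. Then $u$ is independent of $t$, and $u^m$ is bounded and harmonic. Its non-constant modes are combinations of $r^\nu$ and $r^{2-d-\nu}$ with $\nu>0$, so they vanish.
\end{proof}

\section{Proof of Theorem \ref{T2}}

We argue by rescaling, in the manner of Simon \cite{Si}. By (F4), for each solution and each $t^0\in(0,1)$ the supremum of $(t-t^0)^{\gamma/2}[v(t)]_\gamma$ over $t^0<t\le1$ is finite. It suffices to bound it independently of $v$ and $t^0$.

\subsubsection*{Choice of scales} Suppose that there is no such bound. Then there are solutions $v_j$ and numbers $0<\tau_j<t_j\le1$ such that $S_j=[v_j(t_j)]_\gamma$ satisfies
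\[
\tau_j^{\gamma/2}S_j\to\infty,\qquad[v_j(t)]_\gamma\le4S_j\quad\text{for }t_j-\tau_j/2\le t\le t_j .
\]
Choose points $x_j,x_j'$ at distance $\rho_j$ with $|v_j(x_j,t_j)-v_j(x_j',t_j)|\ge S_j\rho_j^\gamma/2$. Then $S_j\rho_j^\gamma\le2$, so $\rho_j\to0$. Put
\[
L_j=\max\{S_j\rho_j^\gamma,\,v_j(x_j,t_j)\},\qquad\sigma_j=\frac{S_j\rho_j^\gamma}{L_j},\qquad\tilde v_j(\cdot,t)=\frac1{L_j}\,v_j\Big(\cdot,\,t_j+\frac{\rho_j^2t}{L_j}\Big).
\]
Then $\tilde v_j$ is the pressure of a solution $\tilde u_j$ for the metric $\rho_j^{-2}g$. In this metric $[\tilde v_j(t)]_\gamma\le4\sigma_j$ on an interval $[-T_j,0]$, where
\[
T_j=\frac{\tau_jL_j}{2\rho_j^2}\ge c\,\tau_jS_j^{2/\gamma}\to\infty .
\]
Moreover $\tilde v_j(x_j,0)\le1$ and $|\tilde v_j(x_j,0)-\tilde v_j(x_j',0)|\ge\sigma_j/2$. Since $tv_j$ is non-decreasing in $t$, we have $\tilde v_j(\cdot,t)\le(1+o(1))\tilde v_j(\cdot,t')$ for $t<t'\le0$ in bounded intervals. In particular the $\tilde v_j$ are locally bounded.

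Along a subsequence, $\sigma_j\to\sigma\in[0,1]$ and the pointed spaces $(\B,\rho_j^{-2}g,x_j)$ converge to a cone $C(Y)$. Here $Y$ is $S^{d-1}$ or a component of $(\partial\B,h(0))$, so $\Ric_Y\ge-\Lambda$ and $\overline\eps(Y)>\gamma$. The convergence is smooth away from the tip and bi-Lipschitz, with constants tending to one, on bounded sets.

\subsubsection*{The case $\sigma>0$} By (F3), a subsequence of $\tilde v_j$ converges locally uniformly to the pressure $v$ of a non-constant solution on $C(Y)\times(-\infty,0]$. It is non-decreasing in $t$, and $v\le C_0(1+r)^\gamma$. By (F1) the convergence is smooth on $\{v>0\}$ away from the tip. Lemma \ref{bern}, applied to $\tilde v_j$ on annuli after scaling, gives \eqref{gradhyp}. This contradicts Proposition \ref{nonlinear}.

\subsubsection*{The case $\sigma=0$} Now $\tilde v_j(x_j,0)=1$ for large $j$. The functions
\[
f_j=\frac{\tilde u_j-\tilde u_j(x_j,0)}{\sigma_j},\qquad F_j=\frac{\tilde u_j^m-\tilde u_j^m(x_j,0)}{\sigma_j}
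\]
satisfy $\partial_tf_j=\Delta F_j$ and are uniformly $\gamma$-H\"older in space on bounded sets. By (F3), a subsequence of $f_j$ converges locally uniformly to a function $f$. Then $\tilde v_j\to1$, and $F_j\to\delta f$ because $m\tilde u_j^{m-1}=\delta\tilde v_j$. So $\partial_tf=\delta\Delta f$ away from the tip, $\sup_t[f(t)]_\gamma<\infty$, and $f$ is not constant. This contradicts Lemma \ref{linear}. \hfill$\square$

\end{document}
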